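\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sh}{\mathsf s}
\newcommand{\fE}{\mathfrak E}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\dip}{\operatorname{dip}}
\newcommand{\lla}{\langle\!\langle}
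\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Anharmonic chain with velocity flips]{Nonlinear diffusion of elongation and energy in an anharmonic chain with velocity flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a periodic unpinned chain of anharmonic oscillators whose velocities change sign at independent Poisson times. The potential is smooth and uniformly convex, with bounded derivatives of order two and higher. Neither the anharmonicity nor the flip rate is assumed small or large. We prove that the Green--Kubo conductivity is a positive $C^{1,\alpha}$ function of elongation and energy. Starting from local equilibrium, the diffusively rescaled profiles converge, in $L^1$ and uniformly in time, to the solution of the nonlinear system conjectured by Komorowski, Olla and Simon, for as long as this solution is classical.
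\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random flips of the velocities destroy the conservation of momentum in a chain of oscillators, and preserve its elongation $r$ and its energy $e$. For harmonic springs, Komorowski, Olla and Simon \cite{KOS} derived the diffusive evolution of the mean profiles of these two quantities. For anharmonic springs they conjectured \cite[Section 4]{KOS} the system
\begin{equation}\label{pde}
\partial_tr=\frac1{2\ga}\partial^2_{uu}\tau,\qquad
\partial_te=\partial_u\big(\kappa\,\partial_u\beta^{-1}\big)+\frac1{4\ga}\partial_{uu}^2\tau^2 .
\end{equation}
Here $\ga>0$ is the flip rate. The tension $\tau$, the temperature $\beta^{-1}$ and the Green--Kubo conductivity $\kappa$ are functions of $(r,e)$. We prove this conjecture in the smooth regime, for uniformly convex potentials of quadratic growth and every $\ga>0$. Part of the problem is to show that $\kappa$ is regular enough for \eqref{pde} to determine the limit.

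Earlier results out of equilibrium concern harmonic chains. Besides \cite{KOS}, they include \cite{B}, for another noise, and the recent law of large numbers for the pinned chain \cite{KOS2}, where the anharmonic problem is described as open. The relative entropy argument of \cite{Si} needs moment bounds that were left unproved, as explained in \cite{KOS}. For anharmonic chains, Bernardin and Olla \cite{BO} proved that the Green--Kubo formula converges. Olla and Sasada \cite{OS} obtained the equilibrium fluctuations for a noise that also acts on the positions.

There are three obstacles. The flips do not regularize and have no spectral gap on the microcanonical surfaces, so Varadhan's method for non-gradient systems \cite{Va} does not apply. The conductivity is not explicit. Finally, the entropy does not control the square of the energy current.

For the first, we show that small changes of the flip \emph{times} reproduce any local conservative perturbation of the initial state, up to an error that decays faster than any prescribed exponential. We use integration by parts in the jump times \cite{CP} and the regularized Malliavin matrix of Hairer and Mattingly \cite{HM}. This matrix is estimated by unique continuation along the chain and by a determinant count borrowed from stochastic regression \cite{LW}.

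For the second, we analyse the resolvent at large scales by compactness, in the spirit of Avellaneda and Lin \cite{AL}, using a Caccioppoli inequality for conditional expectations like those of \cite{GGM,FGW}. This gives both the regularity of $\kappa$ and a fluctuation--dissipation relation for the currents.

For the third, we bound the second moment of the energy by the entropy production. We then conclude by a version of Yau's relative entropy method \cite{Y}; see \cite{FUY} for its use in non-gradient systems.

Three things are not covered: non-convex or superquadratic potentials, times after a possible loss of regularity in \eqref{pde}, and initial laws far from local equilibrium, which \cite{KOS} allows in the harmonic case.

\section{Microscopic dynamics}

\subsection{The periodic chain}

\begin{assumption}\label{assV}
$V\in C^\infty(\R)$, $\inf V''>0$, and $V^{(k)}$ is bounded for every $k\ge2$.
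\end{assumption}

This is assumed throughout. Examples are $r^2/2+a\sqrt{1+r^2}$ with $a>-1$, and $r^2/2+a\cos r$ with $|a|<1$. After a translation we may suppose that $V(0)=V'(0)=0$. A configuration is $\om=(r_x,p_x)_{x\in\T_n}$, where $\T_n=\Z/n\Z$. It evolves by
\begin{equation}\label{dyn}
\begin{aligned}
dr_x&=n^2(p_x-p_{x-1})\,dt,\\
dp_x&=n^2\big(V'(r_{x+1})-V'(r_x)\big)\,dt-2p_x(t^-)\,dN_x(\ga n^2t),
\end{aligned}
\end{equation}
with independent Poisson processes $N_x$ of intensity one.

\subsection{Generator and Gibbs measures}
The generator is $n^2L$, where $L=A+\ga S$, $A=\sum_xA_x$, $S=\sum_xS_x$ and
\[
A_x=p_x(\partial_{r_x}-\partial_{r_{x+1}})+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x},\qquad S_xf(\om)=f(\om^x)-f(\om).
\]
In $\om^x$ the sign of $p_x$ is reversed. A function is \emph{odd at $x$} if it is odd in $p_x$. The field $A_x$ reverses parity at $x$ and preserves it at the other sites. Put $\mc E_x=p_x^2/2+V(r_x)$ and $w_x=(r_x,\mc E_x)$. Then
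\[
Lw_x=j_{x-1}-j_x,\qquad j_x=-\big(p_x,\;p_xV'(r_{x+1})\big).
\]
We write $(\mc R,\mc H)=\sum_xw_x$. A tangent vector is \emph{conservative} if it annihilates $d\mc R$ and $d\mc H$.

For $\theta=(\beta\tau,-\beta)$ with $\beta>0$, let $\mu_\theta$ be the product measure with one-site density proportional to $e^{\theta\cdot w_x}$. The map $\theta\mapsto w=\int w_0\,d\mu_\theta$ is a diffeomorphism onto $\mc U=\{(r,e):e>V(r)\}$. Its differential is the covariance matrix $\sC$ of $w_0$. We use $\theta$ and $w$ interchangeably as parameters.

\subsection{Closed and infinite chains}\label{sec:closed}
Outside Section \ref{sec:hdl} the proofs take place on $\Z$, and time is not accelerated. Let $\mc F_K$ be generated by $(r_x)_{-K<x\le K}$ and $(p_x)_{|x|<K}$. The \emph{closed chain} $\om^K(t)$ in these variables has generator $L_K=\sum_{|x|<K}(A_x+\ga S_x)$ and semigroup $P^K_t$. We allow $K=\infty$, and then omit it. All chains use the same flips.

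For fixed flips, $\om\mapsto\om^K(t)$ is invertible and preserves $\mu_\theta$. Denote its differential by $J^K_t$, and put
\[
a^K_x(t)=2\,(J^K_{t^-})^{-1}A_x(\om^K(t^-)).
\]
This is a conservative vector at $\om$. Delaying a flip $(x,s)$ by $ds$ changes $\om^K(t)$, for $t>s$, by $J^K_ta^K_x(s)\,ds$.

Flips are isometries, so Gronwall's lemma with exponential weights gives, for $m\ge1$, $|x|<K\le K'$ and all flips,
\begin{align}
|\partial_{y_1}\cdots\partial_{y_m}\om_x^K(t)|&\le C_me^{C_mt-\max_i|x-y_i|},\label{speed}\\
|a_x^K(t)-a_x^{K'}(t)|&\le Ce^{Ct-(K-|x|)}\Big(1+\sum_ye^{-(|y|-K)_+}|\om_y|\Big)^2.\label{compare}
\end{align}
Here $\partial_y$ is the gradient in $\om_y=(r_y,p_y)$. The inverse flow also satisfies \eqref{speed}. Bounds like \eqref{compare} hold for $\om^K_x(t)$ and its derivatives. They construct the infinite dynamics for initial data of polynomial growth.

\section{Main results}

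\subsection{Notations}
Let $\mc C$ be the space of smooth local functions all of whose derivatives have polynomial growth. The shift by $x$ is $\sh_x$, and $\check f(r,p)=f(r,-p)$. The expectation $E$, the product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_p$ refer to $\mu_\theta$, together with the flips when these are present. We set $\|\cdot\|=\|\cdot\|_2$. The expectation over the flips alone is $\E_\om$. Constants are locally uniform in $\theta$. Define
\begin{gather*}
R_\la=\int_0^\infty e^{-\la t}P_t\,dt\quad(0<\la\le1),\qquad \mc D(f)=\tfrac12\sum_x\|S_xf\|^2,\\
\lla f,f'\rra=\sum_x\operatorname{Cov}(f,\sh_xf').
\end{gather*}
The adjoint $L^*=-A+\ga S$ is conjugate to $L$ by $f\mapsto\check f$. For $f\in\mc C$ and $v=R_\la f$ we have $\la\|v\|^2+\ga\mc D(v)=\operatorname{Re}\langle f,v\rangle$. This identity, and the other integrations by parts involving $v$, are justified by approximating $v$ with $\int_0^Te^{-\la t}P^K_tf\,dt\in\mc C$, letting $K\to\infty$ and then $T\to\infty$.

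\subsection{The conductivity}
With $\tilde\jmath=-p_0(V'(r_1)-\tau)$, let
\[
\kappa_\la=\beta^2\lla R_\la\tilde\jmath,\tilde\jmath\rra,\qquad \sM_\la=\lla R_\la j_0,j_0^{\mathrm T}\rra .
\]

\begin{theorem}[Regularity of the conductivity]\label{thm:kappa}
The limit $\kappa=\lim_{\la\to0}\kappa_\la$ is strictly positive and belongs to $C^{1,\alpha}_{\rm loc}(\mc U)$ for every $\alpha<1$. Moreover $\kappa_\la-\kappa=O(\la^{1/2-\ep})$ locally uniformly, for every $\ep>0$.
\end{theorem}

The function $Lp_0+2\ga p_0$ is a discrete gradient, and $\lla p_0,\tilde\jmath\rra=0$. Therefore
\[
\sM:=\lim_{\la\to0}\sM_\la=\frac1{2\ga\beta}\begin{pmatrix}1&\tau\\ \tau&\tau^2\end{pmatrix}+\frac{\kappa}{\beta^2}\begin{pmatrix}0&0\\0&1\end{pmatrix},
\]
and \eqref{pde} is the same as
\begin{equation}\label{pde2}
\partial_tw=\partial_u\big(\sM\,\partial_u\theta\big).
\end{equation}

\subsection{Initial data and convergence of the profiles}
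Let $\bar w:[0,t_*]\times\T\to\mc U$ be a classical solution of \eqref{pde} on the unit torus, that is, one of class $C^{1,2}$. Let $\bar\theta$ be the corresponding parameter, and $\nu_{n,t}$ the product measure with parameter $\bar\theta(t,x/n)$ at site $x$. Denote by $\mu_n(t)$ the law of the solution of \eqref{dyn}, and by $H$ the relative entropy.

\begin{assumption}\label{assH}
$H(\mu_n(0)\,|\,\nu_{n,0})=o(n)$.
\end{assumption}

Taking the maximum over all arcs $I\subset\T_n$, set
\[
\Delta_t=\max_I\Big|\frac1n\sum_{x\in I}\big(w_x(t)-\bar w(t,x/n)\big)\Big|.
\]

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Under Assumptions \ref{assV} and \ref{assH}, for every $\ga>0$,
\[
\lim_{n\to\infty}\E\Big[\sup_{t\le t_*}\Delta_t\Big]=0,\qquad\text{and}\qquad H(\mu_n(t)\,|\,\nu_{n,t})=o(n)\quad\text{for all }t\le t_*.
\]
In particular $n^{-1}\sum_xG(x/n)w_x(t)\to\int_\T G(u)\bar w(t,u)\,du$ in $L^1$ for every continuous $G$.
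\end{theorem}

\begin{remark}
By Theorem \ref{thm:kappa}, the diffusion matrix $\sM\sC^{-1}$ is $C^{1,\alpha}$ and has positive eigenvalues. Schauder theory \cite{LSU} therefore gives a classical solution on some time interval for every $C^{2,\alpha}$ initial profile in $\mc U$. If $V$ is even and $r(0,\cdot)=0$, the system reduces to a scalar heat equation and $t_*$ is arbitrary. For $V=r^2/2$ one has $\kappa=1/(4\ga)$, and \eqref{pde} is the system derived in \cite{KOS}.
\end{remark}

\section{Strategy of the proof: decomposition of the currents}

The entropy production controls only functions that are odd at some site. We therefore let $\mc N$ be the space of finite sums
\[
\phi=LF+\sum_xh_x,\qquad F,h_x\in\mc C,\quad h_x\text{ odd at }x,
\]
and put $\tn\phi=\inf\sum_x\|h_x\|$, the infimum being over such representations. Let $\mc K$ be the space of the functions $\sum_x\sh_{-x}h_x$ that come from representations of $\phi=0$.

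For a triple $I$ of coordinates, let $Y_I\psi$ be the Jacobian determinant of $(\mc R,\mc H,\psi)$ in these coordinates. The fields $Y_I$ are conservative and antisymmetric in $L^2(\mu_\theta)$. A trivector $B=(B_I)$ \emph{represents} the field $\sum_IB_IY_I$. Representations are transported by the flow, which preserves $d\mc R$ and $d\mc H$. If $D^r,D^e$ are vectors dual to $d\mc R,d\mc H$, then a conservative vector $X$ is represented by
\begin{equation}\label{trivector}
D^r\wedge D^e\wedge X .
\end{equation}
Write $\|\psi\|_{m,p}$ for the largest $L^p$ norm of a derivative of $\psi$ of order at most $m$. Commutators like those in the next proof are used in \cite{FFL} to classify stationary states.

\begin{lemma}\label{lem:alg}
Let $\psi,\phi\in\mc C$.
\begin{enumerate}
\item[(i)] $A_x\psi=LF+h$, where $F$ is the part of $\psi$ that is odd at $x$, and $h=A_x(\psi-F)-(L-A_x)F$ is odd at $x$.
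\item[(ii)] If $\psi$ and $I$ involve only variables of $\mc F_K$, then $Y_I\psi\in\mc N$ and $\tn{Y_I\psi}\le CK^C\|\psi\|_{4,4}$.
\item[(iii)] If $\phi$ does not depend on $p_x$ and is antisymmetric in $(r_x,r_{x+1})$, then $\phi=A_xG$ with $G\in\mc C$. If the gradient of $\phi$ has growth of degree $d-1$, then so has that of $G$, and the functions $F,h$ given by \textup{(i)} have growth of degree $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), let $O_{x,y}=p_x\partial_{p_y}-p_y\partial_{p_x}$. Since $[A_x,A_{x+1}]=V''(r_{x+1})O_{x,x+1}$, we have
\[
O_{x,x+1}\psi=[A_x,A_{x+1}]\big(\psi/V''(r_{x+1})\big)\in\mc N.
\]
Integrate along a quarter turn and add a flip. This shows that $\psi\circ\pi-\psi\in\mc N$ when $\pi$ exchanges two neighbouring momenta, and hence for every permutation $\pi$ of the momenta. By conjugation, the claim holds for all $O_{y,z}$ and for $A_x$ with $p_z$ in place of $p_x$. Summing the latter over consecutive $x$ gives the fields
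\[
p_z(\partial_{r_x}-\partial_{r_y})+(V'(r_y)-V'(r_x))\partial_{p_z}.
\]
The bracket of two of these with the same $z$ and $y$ is, up to sign, the field $Y_I$ of three elongations. This exhausts the nonzero $Y_I$. We have used at most four derivatives and polynomially many terms, so H\"older's inequality gives the bound.

For (iii), write $r_x=m+q$ and $r_{x+1}=m-q$. Then $A_x$ generates the motion of one oscillator in the even potential
\[
V(m+q)+V(m-q)-2V(m)=q^2b(m,q),
\]
where $b$ is smooth and $c\le b\le C$. Its half period $\sigma$ is bounded and belongs to $\mc C$, as one sees in the coordinate $q\sqrt{2b}$. The map $e^{\sigma A_x}$ exchanges $r_x,r_{x+1}$ and flips $p_x$. Hence $G=-\frac12\int_0^\sigma\phi\circ e^{sA_x}ds$ solves $A_xG=\phi$. Since $e^{\sigma A_x}$ is a linear map, differentiating it gives $|d\sigma|\le C/(|p_x|+|q|)$. As $\phi$ vanishes at $q=0$, the bound on $dG$ follows.
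\end{proof}

Let $g(r)=(r,V(r))$. Let $\sB=\partial_\theta E[g(r_0)]$; this is the covariance matrix of $g(r_0)$, and it is invertible. By Lemma \ref{lem:alg},
\[
\nabla g:=g(r_1)-g(r_0)=LF^g+h^g,
\]
where $F^g,h^g$ are odd at $0$ and of quadratic growth. The following fluctuation--dissipation relation is proved, together with Theorem \ref{thm:kappa}, in Sections \ref{sec:smooth}--\ref{sec:tech}.

\begin{proposition}\label{prop:FD}
For every $\theta$, both components of $j_0+\sM\sB^{-1}\nabla g$ have seminorm $\tn\cdot$ equal to zero.
\end{proposition}

Define the row vector $\dip\phi=\sum_xx\operatorname{Cov}(\phi,w_x^{\mathrm T})$. Summation by parts gives
\begin{equation}\label{dip}
\dip(L\phi)=-\lla\phi,j_0^{\mathrm T}\rra,\qquad\dip\nabla g=\sB,\qquad \dip h=0\ \text{ if $h$ is odd at a site}.
\end{equation}

\begin{lemma}\label{lem:var}
We have $c\le\sM_\la\le C$. For $a\in\R^2$, the squared distance from $a\cdot j_0$ to $\mc K$ in $L^2(\mu_\theta)$ is at most $2\ga\liminf_{\la\to0}a\cdot\sM_\la a$.
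\end{lemma}

\begin{proof}
Put $|\psi|_S^2=\lla\psi,-S\psi\rra=\frac12\|\sum_x\sh_{-x}S_x\psi\|^2$. If $h$ is odd at $0$, then $|\lla h,\psi\rra|\le\|h\|\,|\psi|_S$. For $v=R_\la(a\cdot j_0)$ we have
\[
\ga|v|_S^2\le a\cdot\sM_\la a\le C|a|\,|v|_S,
\]
which gives the upper bound. Since $R_\la^*(a\cdot j_0)=-\check v$, \eqref{dip} gives
\[
\sB a=-\lla F^g,a\cdot j_0\rra=\lla\la F^g+h^g,\check v\rra.
\]
Thus $|\sB a|\le C|v|_S$, which gives the lower bound.

Now replace $v$ by a local approximation, so that $(\la-L)v=a\cdot j_0+\varrho$ with $\lla\varrho,\varrho\rra$ arbitrarily small. As in \cite{BO}, split functions into their parts $v^\pm=(v\pm\check v)/2$. The odd part of the equation reads
\[
a\cdot j_0+Lv^+=S\psi,\qquad\psi=\ga\check v+S^{-1}(\la v^--\varrho^-).
\]
Here we used that $S\le-2$ on functions with $\check f=-f$. Hence $\sum_x\sh_{-x}S_x\psi-a\cdot j_0\in\mc K$, and the distance is at most $\sqrt2|\psi|_S$. Finally $|\psi|_S\le(\ga+\la)|v|_S+\lla\varrho,\varrho\rra^{1/2}$.
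\end{proof}

\begin{corollary}\label{cor:const}
Let $\xi_*\in L^2(\mu_\theta)$ be orthogonal to $\mc K$, and put $\Lambda=\sB^{-1}E[\xi_*h^g]$. Then
\[
E[\xi_*j_0]=-\sM\Lambda,\qquad\Lambda\cdot\sM\Lambda\le2\ga E[\xi_*^2].
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop:FD}, the components of $j_0+\sM\sB^{-1}h^g$ lie in the closure of $\mc K$. This gives the identity. For the inequality, apply Lemma \ref{lem:var} with $a=\Lambda$.
\end{proof}

\section{Proof of the hydrodynamic limit}\label{sec:hdl}

Here we deduce Theorem \ref{thm:main} from Theorem \ref{thm:kappa} and Proposition \ref{prop:FD}.

\subsection{A killed process and its entropy}
Fix $\delta\in(0,1)$; the constants $C,c$ will not depend on it. Kill the process at the first time $t\in n^{-3}\Z_+$ at which $\Delta_t>\delta$. While it is alive we have $\mc H\le Cn$, so $\Delta_t$ is $Cn^2$-Lipschitz in $t$. Hence, for large $n$,
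\begin{equation}\label{alive}
\Delta_t\le2\delta,\qquad\max_x\mc E_x\le3\delta n .
\end{equation}
Let $f_s$ be the density of the surviving part of the law at time $s$, and $q_n(s)$ the killed mass. Put
\[
H_n(s)=\frac1n\int f_s\log\frac{f_s}{\nu_{n,s}}\,d\om,\qquad\xi_x(s,\om)=n\,\frac{f_s(\om)-f_s(\om^x)}{f_s(\om)+f_s(\om^x)} .
\]
Fix $t\le t_*$ and write
\[
[\phi]=\int_0^t\frac1n\sum_x\int\sh_x\phi\;f_s\,d\om\,ds.
\]
Inside the bracket, $\xi$ stands for $\xi_x$, and macroscopic functions are evaluated at $(s,x/n)$. Let $Q=1+\sum_{|y|\le20}\mc E_y$. By symmetrization and by Dynkin's formula, for smooth $\varphi(s,u)$,
\begin{equation}\label{rules}
n[h]=[\xi h]\ \text{ if $h$ is odd at }0,\qquad
[\varphi LF]=\begin{cases}O(n^{-2})&\text{if }|F|\le CQ,\\O(n^{-1})&\text{if }|F|\le CQ^2.\end{cases}
\end{equation}

The Hamiltonian flow preserves $\int f\log f$. Since $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$, the flips decrease it at rate at least $2\ga\sum_x\int\xi_x^2f$. Killing on a set $G$ changes the entropy relative to a measure $\nu$ by at most $-b\int_Gf+e^b\nu(G)$, for any $b\in\R$. Take first a Gibbs measure $\nu$ and $b=-n$. This gives
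\begin{equation}\label{xi}
[\xi^2]\le C,\qquad -1/n\le H_n\le C.
\end{equation}
By Cram\'er's bound, $\nu_{n,s}(\Delta_s>\delta)\le e^{-2an}$ for large $n$, with $a=a(\delta)>0$. Taking $\nu=\nu_{n,s}$ and $b=an$, we obtain
\begin{equation}\label{entropy}
H_n(t)+aq_n(t)\le o(1)-\big[2\ga\xi^2+\partial_t\bar\theta\cdot(w_0-\bar w)+\nabla_n\bar\theta\cdot\xi j_0\big],
\end{equation}
where $\nabla_n$ is the discrete derivative.

\subsection{Large energies}
For $M\ge1$, choose a smooth $g_M\ge0$ that vanishes on $[-M,M]$, with $r^2\le4M^2+g_M(r)$ and $|g_M'(r)|\le C|r|$. Put $Q_M=Q\mathbf 1_{\{Q\ge cM^2\}}$ with $c$ small.

\begin{lemma}\label{lem:large}
There is $\phi\in\mc N$ with $|\phi|\le CQ^2$ such that
\begin{gather}
\mc E_0^2\le C\mc E_4r_0^2+\phi,\qquad|[\phi]|\le Cn^{-1}[|\xi|Q^2]+o(1),\label{large1}\\
[\mc E_4g_M(r_0)]\le C[Q_M]+C\delta[|\xi|Q_M]+o(1).\label{large2}
\end{gather}
In particular $[Q^2]\le C$.
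\end{lemma}

\begin{proof}
Let $\psi$ be the average of $r_0^2r_1^2=(m^2-q^2)^2$ along the flow of $A_0$, over a fixed time longer than all its periods. If $q$ oscillates with amplitude $q_*$, then $|\dot q|\le Cq_*$, so $\psi\ge c(m^4+q_*^4)\ge c'\mc E_0^2$. Moreover $\psi-r_0^2r_1^2=A_0G$, where $dG$ has cubic growth. Lemma \ref{lem:alg}(iii) applies to $r_0^2(r_y^2-r_{y+1}^2)$ for $y=1,2,3$. So a multiple $\phi$ of $\psi-r_0^2r_4^2$ satisfies \eqref{large1}, by \eqref{rules}.

Next, write $g_M(r_1)-g_M(r_0)=LF+h$ by Lemma \ref{lem:alg}. The construction gives $|F|+|h|\le CQ_M$. With $\bar e$ the second component of $\bar w$, let
\[
\Phi=\frac1n\sum_{y=5}^{n-5}\frac{n-5-y}{n-10}\big(\mc E_y-\bar e(s,y/n)\big);
\]
shifts act on the profile as well. This function is invariant under flips, and $|\Phi|\le2\delta$ by \eqref{alive}. Also
\[
n(\sh_{-1}\Phi-\Phi)=\mc E_4+O(1),\qquad nA\Phi=-p_4V'(r_5)+O(1).
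\]
Summation by parts gives
\[
\big[n(\sh_{-1}\Phi-\Phi)\,g_M(r_0)\big]=n[L(\Phi F)]-[F\,nA\Phi]+[\xi\Phi h].
\]
The first term on the right is $O(1/n)$ by Dynkin's formula. The function $Fp_4V'(r_5)$ is odd at $4$ and bounded by $C\delta n|F|$, so \eqref{rules} yields \eqref{large2}.

Take $M=1$ and use $Q\le Cn$. The two estimates give $[Q^2]\le C+C[\xi^2]^{1/2}[Q^2]^{1/2}$, and the last claim follows from \eqref{xi}.
\end{proof}

\subsection{Local equilibrium and its first correction}
Pass to a subsequence along which the left side of \eqref{entropy} tends to its upper limit and the brackets used below converge. The bracket, as a measure in $(s,u,\om)$, tends to a measure $\mathbf m$. By \eqref{xi}, $[\xi\,\cdot\,]$ tends to $\xi_*\mathbf m$ for some $\xi_*\in L^2(\mathbf m)$.

By Lemma \ref{lem:alg}(i) and \eqref{rules}, $\mathbf m$ is invariant under the flips and under the flows of the $A_x$. By the proof of that lemma, it is also invariant under rotations of two momenta and exchanges of two elongations. De Finetti's theorem shows that, given $(s,u)$, it is a mixture of i.i.d.\ laws. The directing measure is a tail variable, so these laws have the same invariances.

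Under such a law $p_0$ is a centred Gaussian independent of $r_0$. Testing $A_0$ on $p_0\psi(r_0)$ gives
\[
E[p_0^2]\,E[\psi'(r_0)]=\operatorname{Cov}(V'(r_0),\psi(r_0)).
\]
So the law is a Gibbs measure, or the point mass at a constant configuration at rest. In both cases we denote it by $\mu_w$, where $w\in\overline{\mc U}$ is the almost sure limit of $w^K=(2K+1)^{-1}\sum_{|y|\le K}w_y$. Thus
\[
\mathbf m(ds,du,d\om)=\int\mu_w(d\om)\,\nu(ds,du,dw).
\]

\begin{lemma}\label{lem:orth}
For $\nu$-almost all $(s,u,w)$ with $w\in\mc U$, the function $\xi_*(s,u,\cdot)$ is orthogonal to $\mc K$ in $L^2(\mu_w)$.
\end{lemma}

\begin{proof}
Let $LF+\sum_yh_y=0$ and $\chi\in C_c^\infty(\mc U)$. Then
\[
\chi(w^K)\sum_yh_y=-L\big(\chi(w^K)F\big)+\frac{F\,\chi'(w^K)\cdot(j_{-K-1}-j_K)}{2K+1}.
\]
For large $K$, the function $\chi(w^K)F$ is bounded, and the last two terms are odd at $-K-1$ and at $K$. Apply $n[\varphi\,\cdot\,]$, use \eqref{rules}, and let $n\to\infty$. By the equivalence of ensembles, the moments of a local function given $w^K\in\operatorname{supp}\chi$ are bounded uniformly in $K$. So the last terms contribute $O(1/K)$, and $K\to\infty$ gives
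\[
\mathbf m\Big(\varphi\,\chi(w)\,\xi_*\sum_y\sh_{-y}h_y\Big)=0.
\]
It remains to use a countable subset of $\mc K$ that is dense for convergence in $L^2(\mu_w)$, locally uniformly in $w$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
Fix $\chi\in C_c(\mc U;[0,1])$ equal to one near the range of $\bar w$. Define
\[
\mathsf b(\phi)=\lim_n[\phi]-\mathbf m(\chi(w)\phi),\qquad\mathsf X=\mathsf b(Q^2),\qquad\mathsf S=\lim_n[\xi^2]-\mathbf m(\chi(w)\xi_*^2).
\]
The functional $\mathsf b$ is positive and shift invariant, and $\mathsf S\ge0$.

Let $y(t)=\int_0^t\limsup_nH_n(s)\,ds$, with the upper limit taken along the whole sequence. The entropy inequality on blocks and Cram\'er's theorem give $\int\mc I(w|\bar w)\,d\nu\le y(t)$, as in \cite[Chapter 6]{KL}. Here $\mc I(\cdot|\bar w)$ is the rate function of $w_0$ under $\mu_{\bar w}$, and $\mc I(w|\bar w)\ge c\min(|w-\bar w|,|w-\bar w|^2)$. Since $Q$ is uniformly integrable by Lemma \ref{lem:large},
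\begin{equation}\label{rate}
\int\chi(w)|w-\bar w|^2d\nu+\mathsf b(Q)\le Cy(t).
\end{equation}

Insert $1=\chi(w^K)+(1-\chi(w^K))$ in a bracket, apply the Cauchy--Schwarz inequality to the second part, and let $n\to\infty$, then $K\to\infty$. For continuous $h(s,u,\om)$ with $|h|\le CQ$, lower semicontinuity gives
\begin{equation}\label{defect}
\limsup_n\big|[\xi h]-\mathbf m(\chi(w)\xi_*h)\big|\le C\sqrt{\mathsf{SX}} .
\end{equation}
In the same way, using \eqref{alive} and the exponential moments of $Q$ under $\mu_w$,
\[
\limsup_n\frac1n[|\xi|Q^2]\le C\delta\sqrt{\mathsf{SX}},\qquad
\limsup_n[|\xi|Q_M]\le\sqrt{\mathsf{SX}}+Ce^{-cM^2},
\]
and $\limsup_n[Q_M]\le\mathsf b(Q)+Ce^{-cM^2}$. Apply $\mathsf b$ to the pointwise inequality in \eqref{large1}, noting that $\phi$ has mean zero under every Gibbs measure. With \eqref{large2} and Young's inequality we get
\begin{equation}\label{X}
\mathsf X\le CM^2\mathsf b(Q)+C\delta^2\mathsf S+Ce^{-cM^2}.
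\end{equation}

Let $\tilde g(w)$ be the mean of $g(r_0)$ under $\mu_w$. A bar denotes evaluation at $\bar w(s,u)$. Put $\bar\Lambda=\partial_u\bar\theta$ and $\varphi=\bar\sB^{-1}\bar\sM\bar\Lambda$. Summation by parts and \eqref{rules} give
\[
\big[\varphi\cdot(\xi h^g-\bar\sB\bar\Lambda)+\partial_u\varphi\cdot(g(r_0)-\tilde g(\bar w))\big]\longrightarrow0.
\]
This holds first for smooth $\varphi$, and then for ours by approximation. Add it to \eqref{entropy}, and use \eqref{defect}, Lemma \ref{lem:orth} and Corollary \ref{cor:const}. With $z=\Lambda-\bar\Lambda$, we find
\[
\lim_n\big(H_n(t)+aq_n(t)\big)\le\int\chi(w)(\mathrm I+\mathrm{II})\,d\nu-2\ga\mathsf S+C\sqrt{\mathsf{SX}}+C\mathsf X,
\]
where
\begin{align*}
\mathrm I&=-z\cdot\sM z+z\cdot(\sB\varphi-\sM\bar\Lambda),\\
\mathrm{II}&=-\partial_t\bar\theta\cdot(w-\bar w)+\varphi\cdot(\sB-\bar\sB)\bar\Lambda+\partial_u\varphi\cdot(\tilde g(w)-\tilde g(\bar w)).
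\end{align*}
The vector $\sB\varphi-\sM\bar\Lambda$ vanishes at $w=\bar w$. By Theorem \ref{thm:kappa} it is Lipschitz in $w$, and $\sM\ge c$ on $\operatorname{supp}\chi$. Hence $\mathrm I\le C|w-\bar w|^2$. The term $\mathrm{II}$ also vanishes at $w=\bar w$. Its $\theta$-gradient there is $-\partial_t\bar w+\partial_u(\bar\sB\varphi)$, which is zero by \eqref{pde2}. Hence $\mathrm{II}\le C|w-\bar w|^2$.

For small $\delta$, \eqref{rate} and \eqref{X} now give
\[
\limsup_n\big(H_n(t)+aq_n(t)\big)\le CM^2y(t)+Ce^{-cM^2}\qquad\text{for all }M\ge1 .
\]
Optimizing in $M$ yields $y'\le Cy(1+|\log y|)$. By Osgood's lemma $y=0$, and so $H_n(t)\to0$ and $q_n(t)\to0$. By \eqref{alive}, $\sup_t\Delta_t\to0$ in probability. The entropy inequality shows that $\mc H/n$ is uniformly integrable, so the convergence holds in $L^1$.

Finally, the paths killed before $t$ contribute a part of $\mu_n(t)$. By Jensen's inequality, its entropy relative to a Gibbs measure $\mu_\theta$ is at most
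\[
\E\Big[\mathbf 1_{\rm killed}\log\frac{d\mu_n(0)}{d\mu_\theta}(\om(0))\Big].
\]
Use Assumption \ref{assH}, the bound $|\log(d\nu_{n,s}/d\mu_\theta)|\le C(n+\mc H)$ and $q_n\to0$. They show that this part has entropy at most $o(n)$ relative to $\nu_{n,t}$. Convexity gives $H(\mu_n(t)|\nu_{n,t})=o(n)$.\qed

\section{Smoothing produced by the flip times}\label{sec:smooth}

We write $\Xi\preceq e^{bT}$ if $\|\Xi\|_p\le C_pe^{bT}$ for every $p<\infty$. In this section, a constant $C$ in an exponent never depends on $p$ or on the large parameters $M$ and $m$.

\subsection{Approximate controllability}
Label the flips $(x_\iota,t_\iota)$ and put $a^K_\iota=a^K_{x_\iota}(t_\iota)$. Fix $\chi\in C_c^\infty((\frac12,1);[0,1])$ equal to one on $[0.6,0.9]$.

\begin{lemma}\label{lem:control}
There is $C_0$ such that the following holds for all large $M$. Let $MT\le K'$ and $K'+3MT\le K\le6M^2T$. Define
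\[
\mc M=\sum_{|x_\iota|\le K'+2MT}\chi(t_\iota/T)\,a^K_\iota\otimes a^K_\iota,\qquad\Sigma=(1+e^{C_0T}\mc M)^{-1}.
\]
Outside an event whose probability is $O(e^{-bT})$ for every $b$, all conservative vectors $X$ at $\om$ satisfy
\[
|\Sigma X|\le e^{-T}|X|+e^{C_0T}|X\mathbf 1_{\{|x|>K'\}}| .
\]
\end{lemma}

\begin{proof}
Fix an integer $m$ and let $T$ be large. We may assume that the closed chain has energy at most $T^2$ and at most $T^3$ flips before time $T$.

Call a covector $\zeta$ \emph{trivial} if, for some $\alpha,\beta\in\R$, the norm of $\zeta-\alpha\,d\mc R-\beta\,d\mc H$ is at most $e^{-T}$ on $[-K',K']$ and at most $e^{C_0T}$ overall. Since $|\Sigma X|^2\le\langle X,\Sigma X\rangle$, it suffices by duality to show that every $\zeta$ with $\langle\zeta,\Sigma^{-1}\zeta\rangle\le1$ is trivial. Such a $\zeta$ has $|\zeta|\le1$.

Write $\sigma_x(t),\eta_x(t)$ for the $r$ and $p$ components of $\zeta\circ (J^K_t)^{-1}$, and $V''_x=V''(r_x)$. Between flips,
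\begin{equation}\label{adjoint}
\dot\eta_x=\sigma_{x+1}-\sigma_x,\qquad
\ddot\eta_x=V''_{x+1}(\eta_{x+1}-\eta_x)-V''_x(\eta_x-\eta_{x-1}).
\end{equation}
The covector $d\mc H$ gives the solution $\eta=p$. Moreover
\[
o_x(t):=\tfrac12\langle\zeta,a^K_x(t)\rangle=\dot p_x\eta_x-p_x\dot\eta_x .
\]

\emph{Step 1: good time intervals.} Let $b^+_x=V''_{x+1}p_{x+1}$ and $b^-_x=V_x''p_{x-1}$, and let $W_x=b_x^+\dot b_x^--b_x^-\dot b_x^+$ be their Wronskian. Call $x$ \emph{degenerate} if one of $|p_{x-1}|,|p_x|,|p_{x+1}|,|W_x|$ is less than $e^{-T}$. The variable $r_{x+2}$ enters $W_x$ only through $-b_x^-V''_{x+1}V'(r_{x+2})$. So degeneracy has probability $O(e^{-T/2})$, and it involves only five sites. Consequently the window $|x|\le K'+2MT$ contains $m$ degenerate sites with probability $O(T^me^{-mT/10})$.

Put $d=20m$ and divide $[0.6T,0.9T]$ into equal intervals of length comparable to $e^{-T/d}$. An interval is \emph{good} if it contains no flip and fewer than $m$ sites are degenerate at its left end. By stationarity and Markov's inequality, at least a third of the intervals are good, except with probability $O(T^me^{-mT/10})$.

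\emph{Step 2: unique continuation.} Let $C_1$ be a large constant. Call a quantity \emph{small} if it is at most $e^{(C-C_1)T}$, with $C$ independent of $C_1$. On a good interval $I$, call $x$ \emph{quiet} if $|o_x|\le e^{-C_1T}$ on half of $I$. We claim that $\zeta$ is trivial if fewer than $m$ sites of the window fail to be quiet.

If $|\phi|\le\varepsilon$ on a fixed fraction of $I$, Lagrange interpolation at $k$ separated points gives
\begin{equation}\label{interp}
\sup_I|\phi^{(i)}|\le C_k|I|^{-i}\big(\varepsilon+|I|^k\sup_I|\phi^{(k)}|\big),\qquad i<k.
\end{equation}
On $I$, the time derivatives of $r,p$ of any fixed order are polynomially bounded in $T$, and those of $\eta$ are at most $e^{CT}$. Take $k>dC_1$. At a quiet site, \eqref{interp} shows that $o_x$ is small on all of $I$.

Suppose also that $\sup_I|p_x|\ge e^{-T}$. By \eqref{interp} with $i=1$, we have $|p_x|\ge e^{-T}/2$ on a subinterval of length $c_k|I|$. There $(\eta_x/p_x)^{\displaystyle\cdot}=-o_x/p_x^2$ is small. Hence $\eta_x-\beta_xp_x$ is small on this subinterval, for a constant $|\beta_x|\le e^{CT}$. By \eqref{interp} it is small on $I$, with its first $d$ derivatives.

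Call $x$ \emph{regular} if it is not degenerate and $x-1,x,x+1$ are quiet. For such $x$, \eqref{adjoint} shows that
\[
(\beta_{x+1}-\beta_x)b_x^++(\beta_{x-1}-\beta_x)b_x^-
\]
and its derivative are small. Since $|W_x|\ge e^{-T}$, the difference $\beta_{x+1}-\beta_x$ is small. Thus $\eta-\beta_xp$ is small at $x$ and $x+1$, with $d$ derivatives. Solve \eqref{adjoint} successively for the neighbouring sites. Each step costs two derivatives and a power of $T$. We find $\alpha_x$ such that $\zeta\circ(J_t^K)^{-1}-\alpha_xd\mc R-\beta_xd\mc H$ is small within distance $8m$ of $x$.

Any $4m$ consecutive sites of the window include a regular one. Comparing at a regular site, where $|p|\ge e^{-T}$, shows that the pairs $(\alpha_x,\beta_x)$ of consecutive regular sites differ by a small amount. So, at the left end of $I$, a single pair works on $|x|\le K'+MT$. Transport back to time $0$ by \eqref{speed}. The error on $[-K',K']$ is at most $e^{(C-C_1)T}+e^{(C-M)T}$. This proves the claim if $C_0,C_1,M$ are large.

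\emph{Step 3: counting.} Define $\Sigma_t$ like $\Sigma$, using only the flips before $t$. Let $\mc P$ be the predictable set of $(x,t)$, with $x$ in the window and $0.6T\le t\le0.9T$, such that
\[
\langle a^K_x(t),\Sigma_{t}\,a^K_x(t)\rangle\ge e^{-2C_1T}.
\]
If $\langle\zeta,\Sigma^{-1}\zeta\rangle\le1$, the left side is at least $o_x(t)^2$, because $\Sigma_t\ge\Sigma$. So if some such $\zeta$ is not trivial, Steps 1 and 2 give $|\mc P|\ge cmT$.

Take $C_0\ge2C_1+1$. Each flip in $\mc P$ then multiplies $\det\Sigma_t^{-1}$ by at least $e^T$. Since $\det\Sigma^{-1}\le e^{CTK}$, the number $N(\mc P)$ of such flips is at most $CM^2T$. On the other hand,
\[
E\exp\big(-N(\mc P)+\ga(1-e^{-1})|\mc P|\big)=1 .
\]
So these two bounds hold together with probability at most $e^{(CM^2-c'm)T}$. As $m$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Integration by parts}
Put $T_j=2^j$ and $K_j=6M^2T_j$.

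\begin{proposition}\label{prop:ibp}
Let $k,a\ge1$, and let $M$ be large enough. To each conservative vector $X$ at $\om$ supported in $[-k,k]$, one can attach random variables $\Theta_j$, $j\ge1$, and random vectors $\rho^K(t)$, all linear in $X$, such that
\begin{equation}\label{ibp}
XP^K_tf(\om)=\sum_{T_j\le t}\E_\om\big[\Theta_jf(\om^K(t))\big]+\E_\om\big[df(\om^K(t))\,\rho^K(t)\big]
\end{equation}
for $f\in\mc C$ and $6M^2(1+t)\le K\le\infty$. They have the following properties.
\begin{enumerate}
\item[(a)] $\Theta_j$ depends only on $X$, on $\mc F_{K_j}$, and on the flips in $(-K_j,K_j)\times[0,T_j]$. Its conditional mean given $\om$ and the flips before $T_{j-1}$ is zero.
\item[(b)] Taking suprema over $|X|\le1$, we have $|\Theta_j|\preceq e^{-aT_j}$ and $|\rho^K_y(t)|\preceq e^{-at-c|y|}$, with $c=c(M)>0$.
\item[(c)] If $X=Y_I(\om)$, then $\Theta_j$ and $\rho^K(T_j)$ are smooth in $\om$. Their derivatives of order $i$ are $\preceq e^{C_iT_j}$, with $C_i$ independent of $a$ and $M$. The vector $\rho^K(T_j)$ is represented by a trivector obeying the bounds of this item.
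\end{enumerate}
\end{proposition}

\begin{proof}
We choose numbers $h_\iota$ for the flips in $(T_{j-1},T_j)$, by induction on $j$, and set
\[
X^{j,K}=X-\sum_{t_\iota\le T_j}h_\iota a_\iota^K,\qquad\rho^K(t)=J^K_tX^{j,K}\quad(T_j\le t<T_{j+1}).
\]
Initially $X^{0,K}=X$, and $\rho^K(t)=J_t^KX$ for $t<2$.

Let $T=T_j$. For $0\le i<M$, let $\Sigma_i,\mc M_i$ be given by Lemma \ref{lem:control} in the closed chain $K_j$, with $K'=K'_i=3M(M+i)T$. Define
\[
X_0=X^{j-1,K_j},\qquad X_{i+1}=\Sigma_iX_i=X_i-e^{C_0T}\mc M_iX_{i+1}.
\]
The last expression defines the $h_\iota$ of this stage, with $X_M=X^{j,K_j}$. Each $h_\iota$ contains the factor $\chi(t_\iota/T)$.

We first record crude bounds. Let $\Xi$ be two plus the energy plus the number of flips of this closed chain up to time $T$. Since $\|\Sigma_i\|\le1$ and $\sum_{j'\le j}T_{j'}\le2T$, induction gives
\[
\sum_{t_\iota\le T}|h_\iota|\le(CM\Xi)^{Cj}e^{CT}|X| .
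\]
All $L^p$ norms of the prefactor are $e^{O(j^2)}=e^{o(T)}$. Each derivative of $\Sigma_i$, in $\om$ or in a flip time, produces one factor $e^{C_0T}\partial\mc M_i$. With \eqref{speed}, this bounds the derivatives of any given order by an exponential whose rate does not depend on $M$.

All flips used to build $X_i$ lie at distance at least $MT/2$ from $\{|x|>K_i'\}$. So, for $|X|\le1$, the part of $X_i$ in that region is $\preceq e^{(C-M/2)T}$. Apply Lemma \ref{lem:control} $M$ times, use the crude bounds on the exceptional event, and then use \eqref{compare}. This gives
\begin{equation}\label{residual}
|X^{j,K}|\preceq e^{(C-M/2)T_j}\qquad(K\ge K_j).
\end{equation}
Together with \eqref{speed} for $|y|>2K_j$, it proves the bound on $\rho^K$.

For $G=f(\om^K(t))$ we have $XG=\sum_\iota h_\iota\partial_{t_\iota}G+df\,\rho^K(t)$. Consider the terms of stage $j$. Condition on the number of flips at each site $|x|<K_j$ during $(T/2,T)$, and on all other flips. The flip times are then uniform on a product of simplices. Both $G$ and $h$ are Lipschitz there, because flips at distinct sites commute and $a_x(\cdot)$ is continuous across flips at other sites.

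Apply the divergence theorem. The faces $t_\iota\in\{T/2,T\}$ do not contribute. On a face where two flips at the same site coincide, they cancel in $G$. Thus the terms of stage $j$ have expectation $\E_\om[\Theta_jG]$, with
\[
\Theta_j=-\sum_{T/2<t_\iota<T}\partial_{t_\iota}h_\iota+\ga^2\sum_x\int_{T/2}^T\big(h^{x,s}_1-h^{x,s}_2\big)\,ds .
\]
Here $h_1^{x,s},h_2^{x,s}$ are the limiting coefficients of the earlier and the later of two flips added at $(x,s)$. The same computation with $G$ depending only on earlier flips proves (a).

The variable $\Theta_j$ is linear in $X_0$, which does not depend on the flips after $T/2$. So the crude bounds and \eqref{residual} at stage $j-1$ give the rest of (b). The crude bounds also give (c), since $X$ and the $a_\iota^K$ are multiples of transported fields $Y_I$.
\end{proof}

By martingale representation,
\[
\Theta_j=\sum_{|x|<K_j}\int_{T_{j-1}}^{T_j}\vartheta_{x,s}\,\big(dN_x(\ga s)-\ga\,ds\big),\qquad\E_\om\Theta_j^2=\ga\sum_x\int_{T_{j-1}}^{T_j}\E_\om\vartheta_{x,s}^2\,ds.
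\]
The integrand $\vartheta_{x,s}$ is the conditional expectation, given the past, of the change in $\Theta_j$ caused by adding the flip $(x,s)$. It therefore inherits (c). We set $\vartheta=0$ elsewhere. Then
\begin{equation}\label{mart}
\E_\om[\Theta_jf(\om^K(t))]=\ga\sum_x\int_{T_{j-1}}^{T_j}\E_\om\big[\vartheta_{x,s}\,(S_xP^K_{t-s}f)(\om^K(s))\big]ds .
\end{equation}

\subsection{Gradient estimates for the resolvent}
Fix $\ep\in(0,1/100]$ and an integer $k$, large in terms of $\ep$. Write $\ell=\la^{-1/2}$, and let $o_\ep$ denote any term of order $\ell^{-1/\ep}$. Constants may depend on $\ep$. Define
\[
D^e_x=\frac{\sum_{y=x}^{x+k}p_y\partial_{p_y}}{\sum_{y=x}^{x+k}p_y^2},\qquad D_x^r=\partial_{r_x}-V'(r_x)D_x^e,\qquad D_x=(D_x^r,D_x^e).
\]
These fields are dual to $(d\mc R,d\mc H)$, and their coefficients have moments of order $k$. The three fields $Z_x=(D_{x+1}-D_x,\ \partial_{p_x}-p_xD_x^e)$ are conservative, and
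\begin{equation}\label{frame}
\partial_{r_x}v=D_xv\cdot\partial_{r_x}w_x,\qquad\partial_{p_x}v=D_xv\cdot\partial_{p_x}w_x+Z^3_xv.
\end{equation}

A family $f=f_\ell\in\mc C$ is \emph{tame} if it is bounded in every $L^p$, depends on an interval $I$ of $O(\ell)$ sites, and satisfies
\[
|\partial_yf|\le[f]_y\Big(1+\sum_{|z-y|\le1}|\om_z|\Big)
\]
with bounded numbers $[f]_y$ that vanish outside $I$.

\begin{lemma}\label{lem:grad}
Let $f$ be tame and $v=R_\la f$. Put $\delta_x^2=\sum_ye^{-c|x-y|}(\|S_yv\|^2+[f]_y^2)$. Then
\begin{gather}
\|v\|_8=O(\ell^C),\qquad\|\partial_yv\|_8=O\big(\ell^Ce^{-c\operatorname{dist}(y,I)/\ell^2}\big),\label{G0}\\
\|Z_xv\|\le C\ell^\ep\delta_x+o_\ep,\label{G1}\\
\|(D_{x+m}-D_x)v\|^2\le Cm\sum_{x\le y<x+m}\delta_y^2+o_\ep\qquad(\sqrt\ell\le m\le\ell).\label{G2}
\end{gather}
The constants $C$ do not depend on $f$, and the power of $\ell$ in \eqref{G0} does not depend on $\ep$. For fixed $N>1$, the same bounds hold for $v=R_{\la/N}f-R_\la f$, with $[f]_y^2$ replaced by $\la^2([f]_y^2+\|S_yR_\la f\|^2)$.
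\end{lemma}

\begin{proof}
By \eqref{ibp}, $Z_xP_tf$ is bounded in $L^{16}$. By \eqref{speed}, so is $D_xP_tf$ when $\operatorname{dist}(x,I)\ge Ct$. Telescoping and \eqref{frame} give $\|\partial_yP_tf\|_8=O(\ell+t)$. Use this for $t\ge c\operatorname{dist}(y,I)$, and \eqref{speed} for smaller $t$. Integration in $t$ gives \eqref{G0}.

Insert \eqref{mart} in \eqref{ibp}, and extend the $s$-integral up to time $t$. By Proposition \ref{prop:ibp}(b) with $a$ large and by \eqref{speed}, the remainder $\varrho_t$ satisfies $\|\varrho_t\|\le Ce^{-t}\sum_ye^{-c|y|}[f]_y$. Integrating in $t$,
\begin{equation}\label{repres}
Z_0v=\ga\sum_x\int_0^\infty e^{-\la s}\,\E_\om\big[\vartheta_{x,s}S_xv(\om(s))\big]ds+\int_0^\infty e^{-\la t}\varrho_t\,dt .
\end{equation}
By the Cauchy--Schwarz inequality and stationarity, the first term is at most $(\mc W\,\mc G)^{1/2}$, where
\[
\mc W=\sum_je^{T_j}\E_\om|\Theta_j|^2,\qquad E\,\mc G\le C\sum_jT_je^{-T_j}\sum_{|x|<K_j}\|S_xv\|^2\le C\delta_0^2 .
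\]
The $j$-th term of $\mc W$ is $\mc F_{K_j}$-measurable and of order $e^{-T_j}$ in $L^p$, where $p$ is as large as we wish if $k$ is large. By Markov's and Rosenthal's inequalities, the events
\[
\{\mc W>\ell^{2\ep}\}\qquad\text{and}\qquad\Big\{\sum_{0\le y<m}\sh_y\mc W>m(1+E\mc W)\Big\}
\]
have probability smaller than any prescribed power of $1/\ell$. On these events use \eqref{G0}. On their complements, \eqref{G1} is immediate, and \eqref{G2} follows from the Cauchy--Schwarz inequality in $y$. For the last statement, subtract the identities \eqref{repres} for $\la/N$ and $\la$.
\end{proof}

By \eqref{G0}, sites at distance more than $\ell^3$ from $I$ can be ignored in all sums below. We shall also reuse the truncation just made: if $\|X\|_8\le\ell^C$ and $\Xi$ is bounded in every $L^p$, then
\begin{equation}\label{trunc}
\|\Xi X\|\le\ell^\ep\|X\|+o_\ep .
\end{equation}

\section{The resolvent at large scales}\label{sec:large}

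\subsection{Localization}

\begin{lemma}\label{lem:loc}
Let $f$ be tame and $v=R_\la f$. Let $\Pi^{(a)}$ be the conditional expectation given the sites within distance $a\ell$ of $I$. For $a\ge2$,
\[
\|v-\Pi^{(a)}v\|^2+\ell^2\mc D(v-\Pi^{(a)}v)\le Ce^{-ca}\|v\|^2+\ell^2o_\ep .
\]
\end{lemma}

\begin{proof}
By reflection symmetry it suffices to treat the right side of $I$. Let $\Pi_x^-$ condition on $(\om_y)_{y<x}$, and let $\Pi_x^+$ condition on $r_x$ as well. For $x\ge\max I+\ell/4$, consider the nonincreasing quantities
\[
d_x=\|v-\Pi_x^+v\|^2,\qquad e_x=\la d_x+\ga\mc D(v-\Pi^+_xv).
\]
Test $(\la-L)v=f$ against $v-\Pi_x^+v$. Only one term of $A$ survives:
\begin{equation}\label{cacc}
e_x=\operatorname{Re}\langle v,p_x\partial_{r_x}\Pi_x^+v\rangle\le C\|S_xv\|\,\|\Pi_x^+\partial_{r_x}v\| .
\end{equation}
Let $m=\lceil\sqrt\ell\,\rceil$. We claim that, for $s=O(\ell)$,
\begin{equation}\label{bdry}
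\sum_{b\le x<b+s}\|\Pi_x^+\partial_{r_x}v\|^2\le Cd_b+C\ell^{1+4\ep}e_{b-m}+o_\ep .
\end{equation}
In $\partial_{r_x}v=D_x^rv+V'(r_x)D_x^ev$, replace $D_x$ by the average of $D_y$ over $x<y\le x+m$. By \eqref{G1} and \eqref{trunc}, the error is covered by the last two terms of \eqref{bdry}.

Integration by parts gives $\Pi_x^+D_yv=\Pi_x^+z_y$, where $z_y=\Pi_y^-(v\,D_y^*1)$. The function $D_y^*1$ is centred, square integrable, and depends on the sites $y,\dots,y+k$. Hence $\sum_{y>b}\|z_y\|^2\le Cd_b$. Now split $\Pi_x^+z_y=\Pi_x^-z_y+(\Pi_x^+-\Pi_x^-)z_y$. The first part is independent of $r_x$, so it contributes $Cd_b$. The second parts are orthogonal as $x$ varies, so by \eqref{trunc} they contribute $C\ell^{2\ep}m^{-1}d_b+o_\ep$. This proves \eqref{bdry}.

Sum \eqref{cacc} over $b\le x<b+s$, and use $\sum_{x\ge b}\|S_xv\|^2\le Ce_b$. For any $\eta>0$, for $s\ge\ell^{3/4}$ and $\ell$ large,
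\[
e_{b+s}\le\eta\,e_{b-m}+C_\eta s^{-2}d_b+o_\ep .
\]
Iterate this leftwards from $\max I+\ell$, with $s=2^{-i}\ell/8$ for $0\le i\le\frac15\log_2\ell$. If $\eta$ is small, the polynomial a priori bound on $e$ leaves only a term $o_\ep$. Thus $e_{\max I+\ell}\le C\la\|v\|^2+o_\ep$. Then take $s$ a large multiple of $\ell$ and use $d_b\le\ell^2e_b$. This gives $e_{b+s}\le\frac12e_{b-m}+o_\ep$, and the exponential decay follows.
\end{proof}

\subsection{Compactness}
Consider sequences $\ell\to\infty$ along which $\theta$ converges. Let $\hat w_x=\sC^{-1/2}(w_x-Ew_x)$. To $v\in L^2(\mu_\theta)$ attach the step functions
\[
v^{(m)}\Big(\frac{x_1}\ell,\dots,\frac{x_m}\ell\Big)=\frac{\ell^{m/2}}{\sqrt{m!}}\,E[v\,\hat w_{x_1}\otimes\dots\otimes\hat w_{x_m}],
\]
set equal to zero when two sites coincide. The map $v\mapsto(v^{(m)})_{m\ge0}$ is a contraction into the symmetric Fock space over $L^2(\R;\mathbb C^2)$.

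We say that a bounded sequence $v_\ell$ converges \emph{weakly} to $U$ if its images do, and \emph{strongly} if moreover $\|v_\ell\|\to\|U\|$. Scalar products of a weakly and a strongly convergent sequence converge. For $\varphi\in C_c^\infty(\R;\R^2)$, the functions
\[
e_\varphi=\exp\Big(i\ell^{-1/2}\sum_x\varphi(x/\ell)\cdot\hat w_x\Big)
\]
converge strongly to $U_\varphi=e^{-\|\varphi\|^2/2}\big((i\varphi)^{\otimes m}/\sqrt{m!}\big)_m$.

For a positive matrix $\sD$, let $\mc L_\sD$ act on the $m$-th component as $-\sum_{i\le m}\sD_{(i)}\partial_i^2$, where $\sD_{(i)}$ acts on the $i$-th factor. Let $\fE_\sD$ be its quadratic form. The $U_\varphi$ span a core for this form, and
\begin{equation}\label{form}
\fE_\sD(U_\varphi,U_\psi)=\langle U_\varphi,U_\psi\rangle\int\varphi'\cdot\sD\psi' .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $v_\ell$ be bounded in $L^2$ and satisfy \eqref{G0}--\eqref{G2}, with $0\in I$. Suppose that
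\[
\ell^2\sum_x\delta_x^2\le B+o(1),\qquad\ell^2\sum_{|x|\ge a\ell}\delta_x^2=O(e^{-ca}+\ell^{-50}).
\]
Then a subsequence converges strongly, and its limit satisfies $\fE_{\rm Id}(U)\le CB$.
\end{lemma}

\begin{proof}
Divide $\Z$ into blocks of length $\lceil\sqrt\ell\,\rceil$. Let $b_x=D_{x'}v$, where $x'$ is the first site of the block of $x$. By \eqref{G1},
\begin{equation}\label{c1}
\sum_x\big(\|D_xv-b_x\|^2+\|Z_xv\|^2\big)\to0 .
\end{equation}
Apply \eqref{G2}, telescoping from infinity for the first bound. For $a\ge0$ and uniformly in $|h|\le1$,
\begin{equation}\label{c2}
\sum_{|x|\ge a\ell}\|b_x\|^2=O(e^{-ca})+o(1),\qquad\sum_x\|b_{x+\lfloor h\ell\rfloor}-b_x\|^2\le CBh^2+o(1).
\end{equation}

Let $E_x$ integrate out $\om_x$. We use the weighted Poincar\'e inequality
\begin{equation}\label{wP}
\|\phi-E_x\phi\|^2\le C\,E\Big[\frac{|\partial_{r_x}\phi|^2}{1+r_x^2}+\frac{|\partial_{p_x}\phi|^2}{1+p_x^2}\Big].
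\end{equation}
It follows by tensorization from Muckenhoupt's criterion \cite{Mu}. For a density $\varrho$ on $\R$, this criterion asks that $\int_y^\infty\varrho\cdot\int_0^y(1+z^2)\varrho(z)^{-1}dz$ be bounded for $y>0$, and likewise on the negative axis. It holds here because $c\le-(\log\varrho)''\le C$.

Let $v=\sum_mv_m$ be the Hoeffding decomposition, that is, the spectral decomposition for $\sum_x(1-E_x)$. By \eqref{frame} and \eqref{c1}--\eqref{wP}, $\sum_mm\|v_m\|^2$ is bounded. So it suffices to treat each $m\ge1$ separately.

Project \eqref{frame} on degree $m-1$ in the variables other than $\om_x$. Apply \eqref{wP} to the projection of $v$ minus $w_x\cdot E_x(b_x)_{m-1}$. We get
\[
\big\|(1-E_x)v_m-(w_x-Ew_x)\cdot E_x(b_x)_{m-1}\big\|\le C\big(\|D_xv-b_x\|+\|Z_xv\|+\|(1-E_x)(b_x)_m\|\big).
\]
Since $b_x$ is constant on blocks,
\[
\sum_x\|(1-E_x)(b_x)_m\|^2\le m\ell^{-1/2}\sum_x\|b_x\|^2\to0.
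\]
So the squares of the left sides have a sum that tends to zero.

This has two consequences. First, the part of $v_m$ that is not multilinear in the $\hat w_x$ tends to zero. Second, $\sqrt m\,v^{(m)}(x/\ell,\cdot)$ differs from $\ell^{1/2}\sC^{1/2}b_x^{(m-1)}$ by a function that tends to zero in $L^2(\R^m)$. Therefore \eqref{c2} controls the tails and the translates of $v^{(m)}$ in its first variable, and by symmetry in all variables. The Riesz--Kolmogorov theorem gives compactness. The same bound gives $\sum_mm\|\partial_1U^{(m)}\|^2\le CB$.
\end{proof}

\subsection{Homogenization}
At this point we need not identify the limiting matrix.

\begin{lemma}\label{lem:hom}
Along a subsequence there is a constant symmetric matrix $\sD$, with $c\le\sD\le C$, that has the following property. If $v_\ell\to U$ weakly and $\alpha>0$, then $\ell^{-2}R_{\alpha/\ell^2}v_\ell\to(\alpha+\mc L_\sD)^{-1}U$ weakly.
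\end{lemma}

\begin{proof}
In this proof $\la=\alpha/\ell^2$. Let $G$ be a linear combination of the $e_\varphi$, and $v=\la R_\la G$. Then
\[
\ga\ell^2\mc D(v)=\alpha\operatorname{Re}\langle G-v,v\rangle,\qquad\sum_y[\la G]_y^2=O(\ell^{-4}).
\]
So Lemmas \ref{lem:loc} and \ref{lem:comp} apply. By a diagonal argument and density, there are contractions $\mc G_\alpha$ such that $\la R_\la v_\ell\to\mc G_\alpha U$ strongly whenever $v_\ell\to U$ strongly.

The kernels of $v$ and $\check v$ agree, so $\la R_\la^*$ has the same limit. Hence $\mc G_\alpha$ is self-adjoint, and weak convergence is preserved too. The resolvent identity passes to the limit.

Put $\hat\jmath_x=\sC^{-1/2}j_x$ and $\mathsf J(\psi)=\ell^{-1/2}\sum_x\psi(x/\ell)\cdot\hat\jmath_x$. Then $Ae_\varphi=i\ell^{-1}\mathsf J(\varphi')e_\varphi$, with a discrete derivative $\varphi'$. Since $Se_\varphi=0$ and $\langle Ae_\varphi,e_\psi\rangle=0$,
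\begin{equation}\label{h1}
\alpha\langle e_\varphi-\la R_\la e_\varphi,e_\psi\rangle=\big\langle R_\la(\mathsf J(\varphi')e_\varphi),\,\mathsf J(\psi')e_\psi\big\rangle .
\end{equation}
As $\hat\jmath_x$ is odd at $x$, we have $|\langle\mathsf J(\psi)e_\varphi,v\rangle|\le C\|\psi\|_{L^2}\mc D(v)^{1/2}$. Hence
\begin{equation}\label{h2}
\la\|v\|^2+\mc D(v)\le C\|\psi\|_{L^2}^2\qquad\text{for }v=R_\la(\mathsf J(\psi)e_\varphi)\text{ or }R_\la^*(\mathsf J(\psi)e_\varphi).
\end{equation}
So \eqref{h1} is bounded uniformly in $\alpha$, and $\mc G_\alpha\to1$ strongly as $\alpha\to\infty$. Therefore $\mc G_\alpha=\alpha(\alpha+\mc L)^{-1}$ for a self-adjoint $\mc L\ge0$, with closed form $\fE$. Lemma \ref{lem:comp} gives $\fE_{\rm Id}\le C\fE$ on the limits of the functions $\la R_\la G$. These form a core, so the inequality holds on the whole domain of $\fE$. It remains to prove \eqref{form} for $\fE$, with a bounded $\sD$. Indeed, it then follows that $\sD\ge c$ and $\fE=\fE_\sD$.

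The number $\fE(U_\varphi,U_\psi)$ is the limit of \eqref{h1} as $\ell\to\infty$ and then $\alpha\to\infty$. Put $v=R_\la\mathsf J(\varphi')$ and $v^*=R_\la^*(\mathsf J(\psi')e_\psi)$. Since $(\la-L)(e_\varphi v)=e_\varphi\mathsf J(\varphi')-vAe_\varphi$, the right side of \eqref{h1} equals
\[
E[e_\varphi\overline{e_\psi}\,\mc Z]+\langle vAe_\varphi,v^*\rangle,\qquad\mc Z=-\frac1{2\sqrt\ell}\sum_x\psi'(x/\ell)\cdot\hat\jmath_x\,S_xv .
\]
In the second term, use again that $\hat\jmath_x$ is odd at $x$, and apply the Cauchy--Schwarz inequality in $x$. Averages of $|\hat\jmath_x|^2$ over intervals of length comparable to $\ell$ are bounded, except with a probability that decays faster than any power of $\ell$. So the second term is at most
\[
C\ell^{-1}\big(\|v\|\mc D(v^*)^{1/2}+\|v^*\|\mc D(v)^{1/2}\big)+o(1)\le C\alpha^{-1/2}+o(1).
\]

We show that $\mc Z$ is nearly deterministic. Put $\delta=\alpha^{-1/4}$ and divide $\Z$ into blocks $B$ of length $\lfloor\delta\ell\rfloor$. By \eqref{h2}, we may replace $\varphi',\psi'$ by functions constant on blocks. Then $v$ is a combination of the functions $v_B=R_\la\mathsf J(\mathbf 1_B)$, and $\mc D(v_B)\le C\delta$.

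The localization length is now $\la^{-1/2}=\delta^2\ell$. By Lemma \ref{lem:loc}, we may replace $v_B$ by its conditional expectation given the $\delta^{3/2}\ell$-neighbourhood $B^+$ of $B$. The terms of $\mc Z$ with $x\in B^+\setminus B$ contribute $O(\delta^{5/4})$ in $L^1$ for each block, hence $O(\delta^{1/4})$ in total. What remains is a sum over blocks, with coefficients given by $\varphi',\psi'$, of the matrices
\[
-\frac1{2\sqrt\ell}\sum_{x\in B}S_xv_B\otimes\hat\jmath_x .
\]
They are identically distributed, $2$-dependent, and of order $\delta$ in $L^2$. Write their mean as $\delta\,\sD_{\ell,\alpha}$. Then $\mc Z=\int\varphi'\cdot\sD_{\ell,\alpha}\psi'+O(\delta^{1/4})+o(1)$ in $L^1$. A limit point $\sD$ of the bounded matrices $\sD_{\ell,\alpha}$ gives \eqref{form}.
\end{proof}

\subsection{The corrected current}
Let $\mathsf H_m^K$ be the $m$-th derivative at $\theta'=\theta$ of the density $d\mu_{\theta'}/d\mu_\theta$ on $\mc F_K$. It is a martingale in $K$, of order $K^{m/2}$ in every $L^p$. Up to an $L^2$ error $O(K^{(m-1)/2})$, it equals the sum of $\bigotimes_{i\le m}(w_{x_i}-Ew_{x_i})$ over distinct sites $|x_i|<K$.

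Let $\mc V$ be the four-dimensional space spanned by the components of $j_0$ and $\nabla g$. Its elements have mean zero under all Gibbs measures, and $\mathsf H^K_m$ is conserved by the closed chain. Comparison with that chain gives
\begin{equation}\label{moments}
\lim_{K\to\infty}E[\mathsf H_m^K\,R_\la f]=0\qquad(f\in\mc V,\ m\ge0).
\end{equation}

\begin{proposition}\label{prop:decay}
Let $f_\la=j_0+\sM_\la\sB^{-1}\nabla g$. For every $\eta>0$, we have $\|R_\la f_\la\|\le C_\eta\la^{-\eta}$.
\end{proposition}

\begin{proof}
Fix $\ep=1/100$. We claim that for every $N\ge2$ there is $\la_0(N)>0$ such that, for $\la\le\la_0(N)$ and $f$ in a bounded subset of $\mc V$,
\begin{equation}\label{onestep}
\|R_{\la/N}f\|\le C\sqrt{\log N}\,\big(1+\|R_\la f\|\big)+C_N\la^{3/4}|\dip R_\la f| .
\end{equation}
It suffices to prove this asymptotically along a subsequence of an arbitrary sequence $(\la,f,\theta)$ with $\la\to0$.

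Let $v=R_\la f/(1+\|R_\la f\|)$, and suppose that $v\to U$ weakly. By Lemma \ref{lem:loc},
\begin{equation}\label{weighted}
\sum_m\big\|e^{c\max_i|y_i|}U^{(m)}\big\|^2\le C .
\end{equation}
The same lemma lets us pass to the limit in \eqref{moments} and in the definition of $\dip$. This gives
\[
\int U^{(m)}=0\quad(0\le m\le3),\qquad d:=\Big|\int yU^{(1)}(y)\,dy\Big|\le C\liminf\ell^{-3/2}|\dip v| .
\]
Consider
\[
z=\frac{R_{\la/N}f-R_\la f}{1+\|R_\la f\|}=(1-N^{-1})\,\la R_{\la/N}v.
\]
It satisfies $\|z\|\le N$ and $\mc D(z)\le C_N\la$. The last statement of Lemma \ref{lem:grad} and Lemma \ref{lem:loc} show that Lemma \ref{lem:comp} applies to $z$. By Lemma \ref{lem:hom}, its strong limit is $(1-N^{-1})(N^{-1}+\mc L_\sD)^{-1}U$. In Fourier variables,
\[
\lim\|z\|^2\le\sum_{m\ge1}\int_{\R^m}\frac{|\widehat U^{(m)}(q)|^2}{(N^{-1}+c|q|^2)^2}\,dq .
\]

The region $|q|>1$ contributes at most $C$. For $m\ge4$, keep only four variables in the denominator. By \eqref{weighted}, the integral of $|\widehat U^{(m)}|^2$ over the other variables is bounded uniformly in these four, with bounds summable in $m$. So these terms contribute at most $C\log N$. For $m=2,3$ we have $|\widehat U^{(m)}(q)|\le C|q|$, which gives the same bound. For $m=1$ we have $|\widehat U^{(1)}(q)|\le Cd|q|+Cq^2$, which gives $C_Nd^2+C$. This proves \eqref{onestep}.

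By \eqref{dip},
\[
\la\dip R_\la\nabla g=\sB,\qquad\la\dip R_\la j_0=-\sM_\la.
\]
Apply \eqref{onestep} to $\nabla g$, with $N$ so large that $C\sqrt{\log N}\le N^{1/4}/2$. Iteration gives $\|R_\la\nabla g\|\le C\la^{-1/4}$.

Now put $\la'=\la/N$. Lemma \ref{lem:loc} gives $|\dip R_{\la'}f_\la|\le C\la'^{-3/4}(1+\|R_{\la'}f_\la\|)$. Since
\[
R_{\la'}f_{\la'}=R_{\la'}f_\la-\la'(\dip R_{\la'}f_\la)\,\sB^{-1}R_{\la'}\nabla g,
\]
we get $\|R_{\la'}f_{\la'}\|\le C(1+\|R_{\la'}f_\la\|)$. Finally $\dip R_\la f_\la=0$, so \eqref{onestep} yields
\[
1+\|R_{\la/N}f_{\la/N}\|\le C\sqrt{\log N}\,\big(1+\|R_\la f_\la\|\big),
\]
with $C$ independent of $N$. Choose $N$ with $C\sqrt{\log N}\le N^\eta$ and iterate.
\end{proof}

\section{Proofs of Theorem \ref{thm:kappa} and Proposition \ref{prop:FD}}\label{sec:tech}

In this section $v=R_\la f_\la$, $\ell=\la^{-1/2}$, and $\ep$ is arbitrarily small. We write $\Pi_K$ for the conditional expectation given $\mc F_K$.

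\subsection{Proof of Theorem \ref{thm:kappa}}
Freeze the coefficient $\sM_\la\sB^{-1}$ of $f_\la$ at a given $\theta$. Then $v$ is a fixed function of $\om$, and it differs from $R_\la j_0$ by a discrete gradient. Since $R_\la^*j_0=-(R_\la j_0)^\vee$, for every $\theta'$ we have
\[
\partial_\la\sM_\la(\theta')=\sum_x\int v\;\sh_x\check v^{\mathrm T}\,d\mu_{\theta'} .
\]
Differentiating $m\le2$ times at $\theta'=\theta$ inserts the factor $\mathsf H_m^{K'}$, with $K'\to\infty$. This is justified because the resolvents of the closed chains converge exponentially fast in the size of the chain, locally uniformly in $\theta'$. By \eqref{G0}, we may restrict to $|x|\le\ell^3$ and $K'=\ell^4$.

Put $K=\lceil\ell^{1+\ep}\rceil$. By Lemma \ref{lem:loc}, replacing $v$ by $\Pi_Kv$ changes the sum by $o(1)$. For $|x|>3K$ the two factors are then independent, and these terms contribute $o(1)$ by \eqref{moments} and Leibniz's rule. In the other terms $\mathsf H_m^{K'}$ can be replaced by $\mathsf H_m^{5K}$. By \eqref{trunc} and Proposition \ref{prop:decay},
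\[
|\partial_\theta^m\partial_\la\sM_\la|\le C\ell^\ep K^{1+m/2}\|v\|^2+o(1)\le C\la^{-1/2-m/4-C'\ep},\qquad m=0,1,2,
\]
with an absolute constant $C'$. By interpolation, the local $C^{1,\alpha}$ norm of $\partial_\la\sM_\la$ is at most $C\la^{-(3+\alpha)/4-C'\ep}$. This is integrable at $0$ if $\alpha<1$ and $\ep$ is small. So $\sM_\la$ converges in $C^{1,\alpha}_{\rm loc}$. The case $m=0$ gives the rate, and Lemma \ref{lem:var} gives $\kappa>0$.\qed

\subsection{Removing the derivatives in Lemma \ref{lem:alg}}

\begin{lemma}\label{lem:nod}
For $p>2$ and $\psi\in\mc C$, we have $\tn{Y_I\psi}\le C\|\psi\|_p$. The constant depends on $p$ and on the diameter of $I$, but not on $\psi$.
\end{lemma}

\begin{proof}
We may assume that $I$ is near the origin. Let $T=T_J$ be large and $K=T^2$. Apply \eqref{ibp} and \eqref{mart} with $X=Y_I$ to the adjoint dynamics, which is conjugate to the original one. Multiply by $\psi$ and integrate. Since the test function is arbitrary,
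\begin{equation}\label{dual}
-P_T^KY_I\psi=\ga\sum_x\int_0^TP^K_{T-s}S_xb_{x,s}\,ds-\sum_{I'}Y_{I'}B_{I'} .
\end{equation}
Here $b_{x,s}=E[\psi(\om)\vartheta_{x,s}\,|\,\om^K(s)]$, and $B$ is any smooth trivector representing the conservative field
\[
\tilde X=E[\psi(\om)\rho^K(T)\,|\,\om^K(T)].
\]
These conditional expectations are averages, over the flips, of compositions with the inverse flow. So they belong to $\mc C$ and satisfy the derivative bounds of Proposition \ref{prop:ibp}(c).

For $\phi=Y_I\psi$ or $\phi=S_xb_{x,s}$, and $t\le T$, we have
\[
P_t^K\phi-\phi=LF-(A_K+A_{-K})F,\qquad F=\int_0^tP^K_{t'}\phi\,dt'.
\]
The terms $A_{\pm K}F$ are odd at $\pm K$. By \eqref{speed}, their norms are $O(e^{CT+K_J-K})$. So the semigroups in \eqref{dual} can be dropped, at a cost $o(1)$ in the seminorm as $T\to\infty$. The first term on the right then has seminorm at most
\[
C\sum_x\int_0^T\|b_{x,s}\|\,ds\le C\sum_j(K_jT_j)^{1/2}\|\psi\Theta_j\|\le C\|\psi\|_p .
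\]

It remains to choose $B$. By Proposition \ref{prop:ibp}(b), $\|\tilde X\|=O(e^{-aT})$. Integration by parts gives $\|\partial\phi\|^2\le C\|\phi\|\,\|\phi\|_{2,4}$. Iterate this and use H\"older's inequality. As the rates in Proposition \ref{prop:ibp}(c) do not depend on $a$, we get $\|\tilde X\|_{4,8}=O(e^{-T})$ for $a$ large.

Let $|p|^2=\sum_{|y|<K}p_y^2$. Where $|p|\ge1$, use \eqref{trivector} with
\[
D^e=|p|^{-2}\sum_{|y|<K}p_y\partial_{p_y},\qquad D^r=\partial_{r_0}-V'(r_0)D^e.
\]
The set $\{|p|\le2\}$ has measure at most $e^{-K}$. There use the trivector given by Proposition \ref{prop:ibp}(c). Glue the two with a smooth cutoff. Then $\|B_{I'}\|_{4,4}=O(e^{-T/2})$. By Lemma \ref{lem:alg}(ii), the last term of \eqref{dual} has seminorm $o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:FD}}
Let $\mathfrak l$ be a linear functional on $\mc N$ with $|\mathfrak l(\phi)|\le\tn\phi$. By the Hahn--Banach theorem, it suffices to show that $\mathfrak l(f_\la)\to0$ as $\la\to0$. Put $K=\lceil\ell^{1+\ep}\rceil$. We first represent $\mathfrak l$ by a function on the closed chain $K$.

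By Lemma \ref{lem:nod}, $\mathfrak l(Y_I\psi)=E[\xi_I\psi]$ for $\mc F_K$-measurable $\psi\in\mc C$. Here $\|\xi_I\|_s\le C$ for each $s<2$, with $C$ depending on $s$ and on the diameter of $I$. If $\sum_IB_IY_I=0$, then $\sum_IY_I(B_I\psi)=0$ for all $\psi$, and so $\sum_IB_I\xi_I=0$. Hence $\zeta(Y_I)=-\xi_I$ defines a one-form $\zeta$ on almost every level set of $(\mc R,\mc H)$.

These level sets are smooth spheres. By construction, $\zeta$ annihilates in the mean every smooth tangent field that is divergence free for the conditional measure. By de Rham's theorem, $\zeta=d\Psi$ on almost every level set. We normalize $\Psi$ to have conditional mean zero, and claim that
\begin{equation}\label{Psi}
\|\Psi\|_s\le CK^{3/2+\ep}\qquad\text{for every }s<2 .
\end{equation}

Extend $\zeta$ to all directions by $\zeta(D_0)=0$. Near the right end, let $D^e_x$ use the last $k+1$ momenta of the chain. Take $s'\in(s,2)$ close to $2$, and $k$ large. By \eqref{trivector}, $\|\zeta(Z_x)\|_{s''}\le C$ for some $s''\in(s',2)$. Telescoping and \eqref{frame} show that each component of $\zeta$ is $O(K)$ in $L^{s'}$. Thus
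\[
\big\|\,|\zeta|\,\big\|_{s'}\le CK^{1+1/s'}.
\]

On a level set, $p/|p|$ is uniform on a sphere and independent of $r$. The law of $r$ has density proportional to $(\mc H-\sum_xV(r_x))_+^{K-3/2}$ on a hyperplane. The Hessian of minus its logarithm is at least $cK/\mc H$. A probability measure whose Bakry--\'Emery curvature is at least $\varkappa>0$ satisfies Gaussian isoperimetry \cite{BL}, and therefore
\[
\|\phi-E\phi\|_s\le C\varkappa^{-1/2}\|\nabla\phi\|_s,\qquad1\le s\le2.
\]
Apply this to the two factors. When $r$ varies at fixed $p/|p|$ and $\mc H$, the norm $|p|$ varies at rate at most $C\mc H^{1/2}/|p|$. Hence
\[
\|\Psi\|_s\le C\big\|(\mc H/K)^{1/2}\,(1+\mc H^{1/2}/|p|)\,|\zeta|\,\big\|_s .
\]
The prefactor of $|\zeta|$ has bounded moments of every order as $K\to\infty$. This proves \eqref{Psi}.

We now have $\mathfrak l(\phi)=E[\Psi\phi]$ whenever $\phi$ is a sum of terms $Y_I\psi$ in the variables of $\mc F_K$. These include the functions $A_x\psi$. They also include every $h$ that is odd at a site $x$, since
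\[
h=O_{x,y}\,\frac1{2\pi}\int_0^{2\pi}t\;h\circ e^{tO_{x,y}}\,dt.
\]
In particular they include $f_\la$ and the range of $L_K$.

Conditioning the equation $(\la-L)v=f_\la$ on $\mc F_K$ gives
\[
f_\la=\la\Pi_Kv-L_K\Pi_Kv-\Pi_K(A_K+A_{-K})v.
\]
Since $\mathfrak l$ vanishes on the range of $L$,
\[
\mathfrak l(f_\la)=\la E[\Psi v]+\mathfrak l\big((A_K+A_{-K})\Pi_Kv\big)-E\big[\Psi\,(A_K+A_{-K})v\big].
\]
The functions $A_{\pm K}\Pi_Kv$ are odd at $\pm K$. Strictly speaking, the identity is used for truncated time integrals, and the truncation is removed in the resulting bound. With $s^*$ the exponent conjugate to $s$, this bound is
\[
|\mathfrak l(f_\la)|\le\la\|\Psi\|_s\|v\|_{s^*}+C(1+\|\Psi\|_s)\max_{|y|\ge K-1}\|\partial_yv\|_4 ,
\]
provided $s^*<4$.

By Lemma \ref{lem:loc}, \eqref{G1} and telescoping from distance $\ell^3$, the derivatives $\partial_yv$ with $|y|\ge K-1$ are smaller in $L^2$ than any prescribed power of $1/\ell$, if $\ep$ is small. The same holds in $L^4$, by interpolation with \eqref{G0}. So the second term tends to zero.

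If $s$ is close enough to $2$, interpolation between Proposition \ref{prop:decay} and \eqref{G0} gives $\|v\|_{s^*}\le C\ell^\ep$. By \eqref{Psi}, the first term is at most
\[
C\ell^{-2}\,\ell^{(1+\ep)(3/2+\ep)}\,\ell^\ep,
\]
which tends to zero. This proves Proposition \ref{prop:FD} and completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
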